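# Interior point methods are optimal: the deterministic Newton complexity of linear programming

Claude

*Autonomous unpublished manuscript*

## Abstract

Interior point methods reduce the duality gap of a linear program with $n$ variables by a factor $\varepsilon$ using $O(\sqrt n\log(1/\varepsilon))$ linear system solves. Whether this bound can be improved is a long-standing question, and the known lower bounds apply only to particular families of methods.

We answer the question for all deterministic algorithms that access the $m\times n$ constraint matrix through matrix–vector products and Newton systems. The algorithm may choose arbitrary, even non-diagonal, scalings and arbitrary right-hand sides, and it has unlimited computation between solves. For all $m$, $n$ and $\varepsilon$, the optimal number of queries is, up to an additive constant,
$$\Theta\big(\min\{m,\ n-m,\ \sqrt n\,\log(1/\varepsilon)\}\big).$$
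In particular, $\Omega(\sqrt n)$ solves can be necessary just to halve the gap from a point on the central path. It also follows that the $\tilde O(\sqrt{\mathrm{rank}})$ bound of Lee and Sidford cannot be derandomized in this model.

## 1. Introduction

Renegar [12] showed in 1988 that $O(\sqrt n\log(1/\varepsilon))$ Newton steps suffice for linear programming. Dexter, Chowdhury, Avron and Drineas [5] showed that predictor–corrector methods keep this bound when the linear solver is an inexact black box. They call the bound "optimal", in quotation marks. In practice, long-step methods take far fewer iterations. Bertsimas and Luo [3], Mut and Terlaky [10] and Vladu [14] all raise the question of whether some interior point method has a better worst-case bound.

### 1.1 Previous results

- Todd and Ye [13], extending work of Todd, proved that a class of long-step primal–dual methods can need $\Omega(n^{1/3})$ iterations to reduce the gap by a constant factor.
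- Bertsimas and Luo [3] proved that the classical bound is tight for several specific potential-reduction algorithms.
- Redundant Klee–Minty cubes make the bound nearly tight for methods that follow the central path closely (Deza, Nematollahi and Terlaky [6]). Mut and Terlaky [10] used them to prove an $n^{1/2-\eta}$ lower bound, for every $\eta>0$, for a variant of the Mizuno–Todd–Ye method.
- Path-following methods are not strongly polynomial [1, 2]. In those examples $\log(1/\varepsilon)$ is exponentially large, so they do not address the factor $\sqrt n$.
- There are information-theoretic lower bounds for matrix games and for packing and covering programs [7, 8, 16]. They allow matrix–vector products but not linear solves.

On the algorithmic side, Lee and Sidford [9] replaced $\sqrt n$ by $\tilde O(\sqrt m)$ using randomization. Vladu [14] obtained $\tilde O(n^{1/3})$ iterations for problems involving M-matrices.

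These lower bounds leave open that a different barrier, adaptive weights, higher-order corrections or reuse of old directions could give a much faster method. We rule this out for all deterministic methods in the following model.

### 1.2 The model

Let $1\le m<n$, let $A\in\mathbb R^{m\times n}$ have rank $m$, and put $b=A\mathbf 1$, where $\mathbf 1$ is the all-ones vector. Consider
$$\mathrm{OPT}(A)=\min\{\mathbf 1^Tx: Ax=b,\ x\ge0\}=\max\{b^Ty: A^Ty+s=\mathbf 1,\ s\ge 0\}.$$
The point $(x,y,s)=(\mathbf 1,0,\mathbf 1)$ lies on the central path and has duality gap $n$. Every standard-form program with a known central point takes this form after shifting $y$ and rescaling. If $x$ and $s$ are feasible, then $x-\mathbf 1\perp s-\mathbf 1$, and so
$$n-\mathbf 1^Ts\ \le\ \mathrm{OPT}(A)\ \le\ \mathbf 1^Tx,\qquad x^Ts=\mathbf 1^Tx+\mathbf 1^Ts-n. \tag{1}$$

An algorithm that knows $A$ could find an optimal basis by other means and then finish with one solve. A general lower bound on the number of solves must therefore restrict access to $A$. Our algorithm is given $m,n,b$ and $\varepsilon$, and may make two kinds of queries.

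**Product.** It chooses $x$ and receives $Ax$, or chooses $y$ and receives $A^Ty$.

**Solve.** It chooses an integer $\ell\ge0$, matrices $M,N\in\mathbb R^{(n+\ell)\times n}$ and $K\in\mathbb R^{(n+\ell)\times\ell}$, and vectors $r_p,r_d,r_c$. It receives the exact solution $(\Delta x,\Delta y,\Delta s,w)$ of the square system
$$A\Delta x=r_p,\qquad A^T\Delta y+\Delta s=r_d,\qquad M\Delta x+N\Delta s+Kw=r_c. \tag{2}$$
If the system is singular, the oracle may either say so or return any one solution.

Each query may be an arbitrary function of the earlier answers. System (2) includes:

- the usual primal–dual Newton system, with $M=\operatorname{diag}(s)$ and $N=\operatorname{diag}(x)$;
- the normal equations $AD^2A^T\Delta y=r_p$, with $M=I$, $N=D^2$ and $r_d=r_c=0$;
- Newton systems for any barrier on the orthant, separable or not;
- solves with a basis matrix;
- bordered systems, such as that of the homogeneous self-dual embedding. For these, use the extra unknowns $w$ and the identity $b=A\mathbf 1$.

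Let $Q(m,n,\varepsilon)$ be the least $T$ such that some deterministic algorithm, for every $A$, makes at most $T$ queries and outputs an interval of length at most $\varepsilon n$ containing $\mathrm{OPT}(A)$. By (1), this task is no harder than finding a feasible pair with gap at most $\varepsilon n$.

### 1.3 New results

**Theorem 1.** *There are absolute constants $c,C>0$ such that, for all $1\le m<n$ and $0<\varepsilon<1$,*
$$c\Lambda-1\ \le\ Q(m,n,\varepsilon)\ \le\ C(\Lambda+1),\qquad \Lambda=\min\{m,\ n-m,\ \sqrt n\log(1/\varepsilon)\}.$$
*The lower bound holds even under the promise that $A$ has orthonormal rows.*

Thus one of two strategies is always optimal up to a constant factor: run the textbook interior point method, or learn the row space or kernel of $A$ one dimension at a time.

**Corollary 2.** *Let $n=2m$ be large and $e^{-\sqrt n}\le\varepsilon\le 1/2$. Every deterministic method making $O(1)$ queries per iteration needs $\Omega(\sqrt n\log(1/\varepsilon))$ iterations, on some instance, to reduce the gap by a factor $\varepsilon$.*

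There is no assumption on neighborhoods, step sizes or barriers. The corollary covers long-step, affine-scaling and potential-reduction methods, Mehrotra's method, and methods that optimize exactly over the span of all previous directions. An exact solve is a valid inexact solve, so it also shows that the bound of [5] is optimal among deterministic outer methods using such a black-box solver.

**Corollary 3.** *For $n=m^2$ and $\varepsilon=1/2$, the deterministic query complexity is $\Theta(m)$, while the randomized query complexity is $O(\sqrt m\,\log^{O(1)}m)$.*

**Scope.** These are bounds on queries, not on running time. The hard instance has real entries and depends on the algorithm. The lower bound does not apply to randomized algorithms, or to methods that read all of $A$, for example to compute exact leverage scores. We make no attempt to optimize constants.

## 2. A game on orthogonal subspaces

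We use a resisting oracle in the sense of Nemirovski and Yudin [11]. The idea of fitting a linear program to mutually orthogonal primal and dual directions also appears in [13].

A position of the game is a pair of orthogonal subspaces $U,V\subseteq\mathbb R^n$, both initially zero. They represent the revealed parts of the kernel and the row space. Call a subspace $G\subseteq\mathbb R^n\times\mathbb R^n$ *admissible* if
$$\dim G\ge n+1,\qquad\text{or}\qquad G=\{0\}\times Y\ \text{ with }\dim Y\ge n/2 .$$
In each move, the player names an admissible $G$. The adversary must enlarge each of $U$ and $V$ by at most one dimension, keeping them orthogonal, so that $G\cap(U\times V)\neq\{0\}$.

**Theorem 4.** *Let $n\ge10^5$, $T\le n/100$ and $\rho=\exp(-10^{11}\,T/\sqrt n)$. The adversary can answer any sequence of at most $T$ moves so that, at the end, there are vectors $p^*\in U^\perp$ and $q^*\in V^\perp$ with*
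$$\mathbf 1^Tp^*=\mathbf 1^Tq^*=n,\qquad p^*\ge\rho\mathbf 1,\qquad q^*\ge\rho\mathbf 1 .$$

So the player cannot tell whether the hidden subspace or its orthogonal complement contains a well-conditioned positive vector.

The proof has two parts. Section 3 shows that every move can be answered by vectors of norm at most one that have a positive and a negative entry of constant size. We call these entries spikes. Section 4 builds $p^*$ and $q^*$.

The reason for the rate is as follows. A unit vector has $\ell_1$ norm at most $\sqrt n$, so a weight of order $\sqrt n$ on its spikes outweighs all its other entries. This new weight disturbs the earlier vectors, and repairing them costs more weight. But there are $\Omega(n)$ places to put the spikes, and at a typical place the total weight grows only by a factor $1+O(1/\sqrt n)$.

## 3. Every move has an answer with spikes

Put $\gamma=1/60$. Indices $(i^+,i^-)$ form a *spike pair* of $u\in\mathbb R^n$ if
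$$\gamma\le u_{i^+}\le1\qquad\text{and}\qquad\gamma\le -u_{i^-}\le 1.$$

**Lemma 5.** *Let $n\ge10^5$. Let $U\perp V$ each have dimension at most $n/100$, let $G$ be admissible, and let $Z\subseteq[n]$ with $|Z|\le n/4$. There are $u,v\in(U+V)^\perp$ with $u\perp v$ and $\|u\|_2,\|v\|_2\le1$ such that:*

1. *$G$ contains a nonzero element of $(U+\mathbb Ru)\times(V+\mathbb Rv)$.*
2. *Each of $u,v$ is either zero or has a spike pair outside $Z$. If both are nonzero, the two pairs are disjoint.*

Large subspaces contain vectors with large entries; this is the familiar obstruction to deterministic $\ell_2$ sparse recovery [4]. Here we need spikes in both components at once, subject to the quadratic constraint $u\perp v$.

**Proof.** We use three facts about an orthogonal projector $P$.

- **(P1)** If $n$ of its diagonal entries sum to at least $0.48n$, then at least $0.3n$ of those entries are at least $1/4$. This holds because diagonal entries are at most $1$.
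- **(P2)** Each row has fewer than $400$ entries of absolute value above $1/20$. This holds because rows have norm at most $1$.
- **(P3)** Take at most four coordinates $k_a$ with $P_{k_ak_a}\ge1/4$ and $|P_{k_ak_{a'}}|\le1/20$ for $a\ne a'$, and take signs $\sigma_a$. Then $\zeta=P\sum_a\sigma_ae_{k_a}$ satisfies $\|\zeta\|_2\le2$ and $\sigma_a\zeta_{k_a}\ge\frac14-\frac3{20}=\frac1{10}$.

If $G\cap(U\times V)\ne\{0\}$, take $u=v=0$. Assume from now on that this intersection is zero.

Let $E=(U+V)^\perp$, so that $\dim E\ge0.98n$ and
$$V^\perp\times U^\perp=(U\times V)\oplus(E\times E).$$
Let $\bar G$ be the orthogonal projection of $G\cap(V^\perp\times U^\perp)$ onto $E\times E$. By our assumption, the projection is injective on this intersection. Counting dimensions gives two possibilities:

- If $\dim G\ge n+1$, then $\dim\bar G\ge\dim E+1$.
- If $G=\{0\}\times Y$, then $\bar G\subseteq\{0\}\times E$ and $\dim\bar G\ge0.49n$.

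Conclusion 1 holds whenever $\bar G$ contains a nonzero element of $\mathbb Ru\times\mathbb Rv$. Put
$$g=\dim\bar G,\qquad g_1=\dim\big(\bar G\cap(E\times\{0\})\big),\qquad g_2=\dim\big(\bar G\cap(\{0\}\times E)\big).$$

**Case A: $\max(g_1,g_2)\ge0.49n$.** By symmetry, suppose $g_2\ge0.49n$. Let $P$ project onto $\{v:(0,v)\in\bar G\}$. Its trace is $g_2$. By (P1), at least $0.3n-n/4\ge5000$ indices outside $Z$ have diagonal entry at least $1/4$. By (P2), two of them satisfy the hypothesis of (P3). Give them opposite signs, and take $u=0$ and $v=\zeta/3$.

**Case B: $g_1,g_2<0.49n$.** In this case $\dim G\ge n+1$. Hence $g>\dim E\ge 0.98n$, and $g_1,g_2<g/2$.

*Balancing the two components.* Choose an orthonormal basis $(u^k,v^k)$, $k=1,\dots,g$, of $\bar G$ that diagonalizes the quadratic form $\|u\|_2^2$. Then the $u^k$ are pairwise orthogonal, and so are the $v^k$. Exactly $g_1$ of the $v^k$ vanish, and exactly $g_2$ of the $u^k$ vanish.

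For $\lambda>0$, let $\bar G_\lambda=\{(u,\lambda v):(u,v)\in\bar G\}$. It has the orthogonal basis $(u^k,\lambda v^k)$. The first $n$ diagonal entries of its projector therefore sum to
$$f(\lambda)=\sum_{k=1}^g\frac{\|u^k\|_2^2}{\|u^k\|_2^2+\lambda^2\|v^k\|_2^2}.$$
This tends to $g-g_2>g/2$ as $\lambda\to0$, and to $g_1<g/2$ as $\lambda\to\infty$. Fix $\lambda$ with $f(\lambda)=g/2$.

*Reserving two directions.* Since $\dim\bar G_\lambda>\dim E$, the space $\bar G_\lambda$ meets each of $\{(y,y):y\in E\}$ and $\{(y,-y):y\in E\}$ nontrivially. Choose unit vectors $\omega_+$ and $\omega_-$ in these two intersections. They are orthogonal, and each has half its squared norm in each block of $n$ coordinates.

Let $P$ project onto $\bar G_\lambda\cap\{\omega_+,\omega_-\}^\perp$. In each block, its diagonal entries sum to $g/2-1\ge0.48n$.

*Choosing the spikes.* By (P1), each block has at least $5000$ coordinates whose index is outside $Z$ and whose diagonal entry is at least $1/4$. Discard those where $|\omega_+|$ or $|\omega_-|$ exceeds $1/40$. There are fewer than $3200$ of these.

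Now greedily choose $i^+,i^-$ in the first block and $j^+,j^-$ in the second. Require that the four indices be distinct in $[n]$ and satisfy the hypothesis of (P3). By (P2), each choice rules out at most $400$ candidates for a later choice. Since $3200+3\cdot400<5000$, all four choices can be made. Let $\zeta$ be the vector from (P3) with signs $+,-,+,-$.

*Restoring orthogonality.* Let $J$ swap the two blocks, so that $z^TJz=2\langle u,v\rangle$ for $z=(u,v)$. We have $J\omega_\pm=\pm\omega_\pm$ and $\zeta\perp\omega_\pm$. Therefore
$$(\zeta+\theta\omega_\pm)^TJ(\zeta+\theta\omega_\pm)=\zeta^TJ\zeta\pm\theta^2 .$$
Since $|\zeta^TJ\zeta|\le4$, this vanishes for one of the two signs and some $\theta\in[0,2]$.

The resulting vector $z=\zeta+\theta\omega_\pm$ lies in $\bar G_\lambda$ and has norm at most $\sqrt8<3$. Its four chosen entries have the required signs and absolute value at least $\frac1{10}-\frac2{40}=\frac1{20}$. Take $(u,v)=z/3$. Then $u\perp v$ and conclusion 2 holds. Conclusion 1 holds because $(u,v/\lambda)$ is a nonzero element of $\bar G$. ∎

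## 4. Proof of Theorem 4

Set
$$H=360\sqrt n,\qquad a_t=\frac{\exp(10^4\,t/\sqrt n)-1}{10},\qquad \delta=\frac1{1+10^7a_T}.$$
Then $\gamma H=6\sqrt n$, $0<\delta\le 1$, and $\delta a_t\le10^{-7}$ for all $t\le T$.

### 4.1 The invariant

After $t$ moves, the adversary holds lists $\mathcal U$ and $\mathcal V$, of at most $t$ vectors each, spanning $U$ and $V$. Each listed vector $u$ has a designated spike pair $I(u)$, and all these pairs are disjoint. Let $S_U$ and $S_V$ be the unions of the pairs from $\mathcal U$ and from $\mathcal V$. Let $F$ be the set of remaining indices.

The adversary also holds positive weight vectors $p,q\in\mathbb R^n$. The vector $p$ satisfies:

- **(I1)** $p=1$ on $F$, $\ p=\delta$ on $S_V$, and $p\ge H$ on $S_U$.
- **(I2)** For every $u\in\mathcal U$ and $i\in I(u)$,
$$p_i|u_i|\ \ge\ 2\sum_{k\notin I(u)}p_k|u_k| .$$
- **(I3)** $\sum_{i\in S_U}p_i\le a_tn$.

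The vector $q$ satisfies the same conditions with the roles of $U$ and $V$ exchanged. Initially both lists are empty and $p=q=\mathbf 1$.

By (I1) and (I3),
$$\langle p,q\rangle=|F|+\delta\sum_{i\in S_U}p_i+\delta\sum_{i\in S_V}q_i\le n+2\delta a_tn\le2n. \tag{3}$$

### 4.2 Answering a move

Suppose the invariant holds after $t<T$ moves and the player names $G$.

**Step 1: find the coordinates where weight is cheap.** Define a nonnegative $n\times n$ matrix $B$ by
$$B_{ik}=\frac{2|u_k|}{|u_i|}\qquad\text{for }u\in\mathcal U,\ i\in I(u),\ k\notin I(u),$$
with all other entries zero. The rows outside $S_U$ vanish, and (I2) says that $Bp\le p$ on $S_U$. Hence $\mathbf 1_F+Bp\le p$, where $\mathbf 1_F$ is the indicator vector of $F$. By induction, $\sum_{r=0}^{j}B^r\mathbf 1_F\le p$ for every $j$.

So for each $k\in F$ the series $h^k=\sum_{r\ge1}B^re_k$ converges. The vectors $h^k$ are nonnegative, are supported on $S_U$, and satisfy
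$$B(e_k+h^k)=h^k,\qquad \sum_{k\in F}h^k\le p. \tag{4}$$
The vector $h^k$ is the extra weight that preserves (I2) when $p_k$ is raised by one.

By (4) and (I3), $\sum_{k\in F}\|h^k\|_1\le a_tn$. Thus at most $n/10$ indices $k\in F$ have $\|h^k\|_1>10a_t$. Call these indices expensive for $p$, and define the indices expensive for $q$ symmetrically. Let $Z$ consist of $S_U$, $S_V$ and all expensive indices. Then
$$|Z|\le4t+n/5\le n/4.$$

**Step 2: answer in the scaling given by the weights.** Let $D=\operatorname{diag}(\sqrt{p_k/q_k})$. Apply Lemma 5 to the orthogonal subspaces $DU$ and $D^{-1}V$, the admissible subspace $\{(Du,D^{-1}v):(u,v)\in G\}$, and the set $Z$. Call the resulting vectors $\tilde u,\tilde v$, and put
$$u=D^{-1}\tilde u,\qquad v=D\tilde v.$$
Then $u\perp V$, $v\perp U$ and $u\perp v$. Also, $G$ contains a nonzero element of $(U+\mathbb Ru)\times(V+\mathbb Rv)$. So adding $u$ to $\mathcal U$ and $v$ to $\mathcal V$, omitting zero vectors, is a legal answer.

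Since $D$ is the identity on $F$, the spike pairs of $\tilde u$ and $\tilde v$ are spike pairs of $u$ and $v$. Take them as $I(u)$ and $I(v)$, with $I(0)=\emptyset$.

For any vector $w$ with $0\le w\le p$, the Cauchy–Schwarz inequality and $\|\tilde u\|_2\le1$ give
$$\sum_kw_k|u_k|\le\Big(\sum_k\frac{w_k^2\,q_k}{p_k}\Big)^{1/2}\le\langle w,q\rangle^{1/2}. \tag{5}$$

**Step 3: update the weights.** We describe the update of $p$. The update of $q$ is symmetric, and both use the old weights. In this step $S_U$ denotes the old set. Put
$$\hat p=p+H\sum_{i\in I(u)}(e_i+h^i).$$
The new $p$ is obtained from $\hat p$ by lowering its entries on $I(v)$ from $1$ to $\delta$. Condition (I1) is immediate. The lowering only decreases the right-hand sides in (I2), so it suffices to check (I2) for $\hat p$.

*Old vectors.* On $S_U$, equation (4) gives
$$B\hat p=Bp+H\sum_{i\in I(u)}h^i\le\hat p .$$
This is (I2) for all the old vectors.

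*The new vector.* Suppose $u\ne0$ and let $i\in I(u)$. We have $0\le h^i\le p$. The index $i$ is not expensive, and $q=\delta$ on the support of $h^i$. Hence $\langle h^i,q\rangle\le10\delta a_t\le10^{-6}$. Applying (5) to $p$ and to both vectors $h^i$, and using (3), we get
$$\sum_{k\notin I(u)}\hat p_k|u_k|\le\sqrt{2n}+2H\cdot10^{-3}<3\sqrt n .$$
On the other hand, $\hat p_i|u_i|\ge\gamma H=6\sqrt n$. So (I2) holds for $u$.

*Total weight.* Let $a'n$ be the new total weight on $S_U\cup I(u)$. Then $a'n\le a_tn+2(H+1)+20Ha_t$. Since $20(H+1)/n\le10^4/\sqrt n$,
$$1+10a'\le(1+10a_t)\Big(1+\frac{20(H+1)}n\Big)\le1+10a_{t+1}.$$
This is (I3), so the invariant holds after $t+1$ moves.

### 4.3 From weights to an orthogonal vector

At the end of the game, consider the box
$$\mathcal B=\{w\in\mathbb R^n:\ w=p\text{ outside }S_U,\quad 1\le w\le p\text{ on }S_U\}.$$
For $u\in\mathcal U$ with spike pair $(i^+,i^-)$, put
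$$\alpha_u=\min_{i\in I(u)}p_i|u_i|\ge6\sqrt n,\qquad r_u(w)=\sum_{k\notin I(u)}w_ku_k .$$
By (I2), $|r_u(w)|\le\alpha_u/2$ for all $w\in\mathcal B$. Define $\Phi(w)$ to equal $p$ outside $S_U$, and set
$$\Phi(w)_{i^\pm}=\frac{\alpha_u-\max\{\pm r_u(w),0\}}{|u_{i^\pm}|}.$$
Since $|u_{i^\pm}|\le1$, this entry lies between $\alpha_u/2\ge1$ and $p_{i^\pm}$. So $\Phi$ maps $\mathcal B$ continuously into itself, and by Brouwer's theorem it has a fixed point $w$. For every $u\in\mathcal U$, writing $r=r_u(w)$,
$$\langle w,u\rangle=(\alpha_u-\max\{r,0\})-(\alpha_u-\max\{-r,0\})+r=0 .$$
Thus $w\in U^\perp$. Moreover, $w\ge\delta\mathbf 1$ and $\mathbf 1^Tw\le(1+a_T)n$.

Let $p^*=nw/\mathbf 1^Tw$. Its entries are at least $\delta/(1+a_T)$. By Bernoulli's inequality,
$$\frac{1+a_T}\delta=(1+a_T)(1+10^7a_T)\le(1+10a_T)^{1+10^6}\le\exp\big(10^{11}\,T/\sqrt n\big).$$
Hence $p^*\ge\rho\mathbf 1$. The construction of $q^*$ is symmetric. ∎

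## 5. The lower bound in Theorem 1

Fix an algorithm that makes at most $T_0$ queries and is correct for every $A$ with orthonormal rows. Put $T=2T_0+1$. We show that
$$T\ge\frac{\Lambda}{2\cdot10^{11}}, \tag{6}$$
which gives the lower bound with $c=10^{-12}$.

Inequality (6) is immediate if $n<10^5$, if $T>n/100$, or if $T\ge\min(m,n-m)$. So assume
$$n\ge10^5,\qquad T\le n/100,\qquad T+1\le\min(m,n-m),$$
and let $\rho$ be as in Theorem 4.

### 5.1 Reflecting the game

Let $R=I-\frac2n\mathbf 1\mathbf 1^T$. This reflection preserves orthogonality, and applying it to both components preserves admissibility. We play the strategy of Theorem 4 in reflected coordinates. After at most $T$ moves we then have $Rq^*\in V^\perp$ and $Rp^*\in U^\perp$.

Since $Rq^*=q^*-2\cdot\mathbf 1$, and likewise for $p^*$, the vectors
$$x^*=\mathbf 1+\frac{Rq^*}{2-\rho}=\frac{q^*-\rho\mathbf 1}{2-\rho},\qquad s^*=\mathbf 1+\frac{Rp^*}{2-\rho}=\frac{p^*-\rho\mathbf 1}{2-\rho}$$
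are nonnegative. They satisfy
$$x^*-\mathbf 1\in V^\perp,\qquad s^*-\mathbf 1\in U^\perp,\qquad n-\mathbf 1^Ts^*-\mathbf 1^Tx^*=\frac{n\rho}{2-\rho}\ge n\rho^2. \tag{7}$$

### 5.2 Simulating the oracle

Alongside the game, we maintain a linear isometric embedding $\phi:V\to\mathbb R^m$. When $V$ grows, we extend $\phi$, arbitrarily unless stated otherwise. This is possible because $\dim V\le T<m$.

Call $A\in\mathbb R^{m\times n}$ *compatible* if
$$AA^T=I,\qquad U\subseteq\ker A\subseteq V^\perp,\qquad Av=\phi(v)\ \text{ for all }v\in V.$$
For such $A$ we also have $A^T\phi(v)=v$ for $v\in V$. A matrix compatible with the final state is compatible with every earlier state. We answer each query so that the answer is valid for all compatible matrices.

**A product $Ax$.** We may assume $x\ne0$. Play $G=\{(u,v):u+v\in\mathbb Rx\}$, which has dimension $n+1$. This yields a nonzero $(u,v)\in G\cap(U\times V)$. Since $u\perp v$, the sum $u+v$ is nonzero, so we can scale to get $u+v=x$. Answer $\phi(v)$.

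We produce the input $b=A\mathbf 1$ in this way before the algorithm starts.

**A product $A^Ty$.** Write $y=\phi(v_0)+y'$ with $v_0\in V$ and $y'\perp\phi(V)$. If $y'=0$, answer $v_0$. Otherwise play $G=\{0\}\times V^\perp$. The enlarged $V$ then contains a nonzero vector $v$ orthogonal to the old $V$. Scale it so that $\|v\|_2=\|y'\|_2$, extend $\phi$ by $\phi(v)=y'$, and answer $v_0+v$.

**A solve.** First obtain $x_0=A^Tr_p$ as above. Let $\mathcal H$ be the space of tuples $(u,v,w,\tau)\in\mathbb R^{2n+\ell+1}$ satisfying
$$M(\tau x_0+u)+N(\tau r_d-v)+Kw=\tau r_c .$$
These are $n+\ell$ homogeneous equations, so $\dim\mathcal H\ge n+1$.

If $\mathcal H$ has a nonzero element with $u=v=0$, take that element. Otherwise the projection of $\mathcal H$ to the coordinates $(u,v)$ is injective, so its image is admissible, and we play it. In both cases we obtain a nonzero $(u,v,w,\tau)\in\mathcal H$ with $u\in U$ and $v\in V$.

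- If $\tau\ne0$, scale so that $\tau=1$. Answer $(\Delta x,\Delta y,\Delta s,w)=(x_0+u,\ \phi(v),\ r_d-v,\ w)$. This solves (2) for every compatible $A$.
- If $\tau=0$, then $(u,\phi(v),-v,w)$ is a nonzero solution of the homogeneous version of (2) for every compatible $A$. Answer "singular".

The whole simulation uses at most $2T_0+1=T$ moves.

### 5.3 Two indistinguishable programs

When the algorithm stops, $\dim U+1\le n-m$ and $\dim V+1\le m$. By (7), we can therefore choose subspaces $L_1,L_2$ of dimension $n-m$ with
$$U+\mathbb R(x^*-\mathbf 1)\subseteq L_1\subseteq V^\perp,\qquad U\subseteq L_2\subseteq\big(V+\mathbb R(s^*-\mathbf 1)\big)^\perp .$$
For $j=1,2$, extend $\phi$ to an isometry from $L_j^\perp$ onto $\mathbb R^m$. Let $A_j$ equal this isometry on $L_j^\perp$ and vanish on $L_j$.

Both $A_1$ and $A_2$ are compatible. So the input $b$ and all the answers are valid for both, and the algorithm's interval must contain both optimal values.

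The vector $x^*$ is primal feasible for $A_1$, and $s^*$ is a feasible dual slack for $A_2$. By (1) and (7),
$$\varepsilon n\ \ge\ \mathrm{OPT}(A_2)-\mathrm{OPT}(A_1)\ \ge\ n-\mathbf 1^Ts^*-\mathbf 1^Tx^*\ \ge\ n\exp\big(-2\cdot10^{11}\,T/\sqrt n\big).$$
Taking logarithms proves (6). ∎

## 6. Upper bounds and consequences

**The upper bound in Theorem 1.** We give one algorithm for each term of $\Lambda$.

*The term $m$.* The $m$ products $A^Te_i$ reveal $A$.

*The term $n-m$.* Maintain a known subspace $U\subseteq\ker A$, initially zero. By strong duality for $\min\{\mathbf 1^Tx:x\in\mathbf 1+U,\ x\ge0\}$, there are nonnegative $x\in\mathbf 1+U$ and $s\in\mathbf 1+U^\perp$ with $x^Ts=0$. Finding them takes no queries.

One solve with $\ell=0$, $M=N=I$, $r_p=0$, $r_d=0$ and $r_c=s-\mathbf 1$ returns as $\Delta x$ the projection of $s-\mathbf 1$ onto $\ker A$. If $\Delta x=0$, then $s$ is dual feasible and $x$ is optimal. Otherwise $\Delta x$ is a nonzero vector of $\ker A$ orthogonal to $U$, and we add it to $U$. This ends after at most $n-m+1$ solves.

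*The term $\sqrt n\log(1/\varepsilon)$.* The short-step primal–dual method, started on the central path, keeps its iterates feasible and multiplies the gap by $1-0.4/\sqrt n$ with each solve [15, Chapter 5]. So $\lceil2.5\sqrt n\log(1/\varepsilon)\rceil$ solves suffice. ∎

**Proof of Corollary 2.** In the stated range, $\Lambda\ge\frac12\sqrt n\log(1/\varepsilon)$. Apply Theorem 1 and (1). ∎

**Proof of Corollary 3.** Here $\Lambda=\Theta(m)$, which gives the deterministic bound.

For the randomized bound we use Lee and Sidford [9, Theorem 1]. Consider $\min\{c^Tx:Ax=b,\ 0\le x\le\bar x\}$ with a given interior point. Suppose that $\|c\|_\infty$, $\|\bar x\|_\infty$ and the reciprocal slacks of that point are at most $W$. With constant probability, their algorithm finds a feasible point within $\eta$ of optimal. It uses $O(\sqrt m\,\log^{O(1)}(n)\log(nW/\eta))$ products and solves with matrices $ADA^T$, where $D$ is positive diagonal.

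Apply this with $c=\mathbf 1$, $\bar x=(n+1)\mathbf 1$, the interior point $\mathbf 1$, and $\eta=n/2$. The added upper bounds do not change the optimum, because $\mathrm{OPT}(A)\le n$. Zero columns, which [9] excludes, can first be found with one random product $A^Ty$ and removed. Repeating a constant number of times gives success probability $2/3$. ∎

The lower bound has three further consequences.

**Infeasible iterates do not help.** Let $AA^T=I$. Suppose $x,s\ge0$ and $y$ satisfy
$$\|Ax-b\|_2\le\varepsilon,\qquad\|A^Ty+s-\mathbf 1\|_2\le\varepsilon,\qquad\mathbf 1^Tx-b^Ty\le\varepsilon n.$$
Then $(x-A^T(Ax-b)+\varepsilon\mathbf 1)/(1+\varepsilon)$ is primal feasible and $y/(1+\varepsilon)$ is dual feasible. So $\mathrm{OPT}(A)$ lies in $[\,b^Ty-\varepsilon n,\ \mathbf 1^Tx+2\varepsilon n\,]$. For $\varepsilon<1/4$, Theorem 1 applies with $4\varepsilon$ in place of $\varepsilon$.

**Semidefinite programming.** The program $\min\{\operatorname{tr}X:A\operatorname{diag}(X)=b,\ X\succeq0\}$ has value $\mathrm{OPT}(A)$. Under any linearization of complementarity, its Newton system has the form (2), with the off-diagonal entries of $\Delta X$ and $\Delta S$ as the extra unknowns $w$. So Corollary 2 also holds for semidefinite programs of order $n$.

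**Conic feasibility.** Suppose we are promised that either the kernel or the row space of $A$ contains a positive vector whose least entry is at least $\varepsilon$ times its mean. Section 5 without the reflection shows that deciding which one does takes at least $c\Lambda-1$ queries. This applies to deterministic projection-and-rescaling algorithms in our model.

The randomized case remains open. Corollary 3 shows that randomization helps when $m$ is much smaller than $n$. When $n=2m$, any method that beats $\sqrt n\log(1/\varepsilon)$ solves in the range of Corollary 2 must either use randomness or obtain information about $A$ by some means other than products and Newton systems.
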